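\documentclass{article}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{{\bf Proof.}}{\hfill$\square$\vskip 2ex}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GF}{\mathcal{A}}
\newcommand{\sgn}{\mathrm{sign}}

\title{Resolution into peakons of the dissipative solutions to the Degasperis-Procesi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A collision of peakons in the Degasperis-Procesi equation creates a shock, after which the solution continues as an entropy solution and loses energy. We determine the long-time behaviour of all entropy solutions in $L^2\cap L^\infty$, with no assumption on the sign of the momentum. We prove that the shocks fade away and that the solution splits, uniformly on the line, into a finite or infinite train of peakons and antipeakons with constant amplitudes. In particular, an $n$-peakon ends as a train of at most $n$ peakons with the same total momentum. The proof uses the first integrals of the equation, which are no longer conserved but still have limits.
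\end{abstract}

\section{Introduction}
The subject of this paper is the Degasperis-Procesi equation \cite{DP}
\begin{equation}\label{eqDP}
u_t-u_{xxt}+4uu_x-3u_xu_{xx}-uu_{xxx}=0,\qquad t\geq0,\quad x\in\R.
\end{equation}
In terms of the momentum density $m=u-u_{xx}$ it reads $m_t+um_x+3u_xm=0$. Like the Camassa-Holm equation \cite{CH}, it is integrable \cite{DHH} and has the travelling waves $ce^{-|x-ct|}$. We call them peakons for both signs of $c$. Both equations also have $n$-peakon solutions, whose peaks may collide in finite time.

For the Camassa-Holm equation, Kry\'nski \cite{K} used the first integrals to prove that the dissipative prolongation of an $n$-peakon is an $(n-1)$-peakon with the same momentum. The motion after the collision is therefore integrable again. For \eqref{eqDP} a collision produces a jump \cite{L,SZ}, and the solution takes the form of a shockpeakon
\begin{equation}\label{shockpeakon}
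u(t,x)=\sum_{i=1}^n\big(p_i(t)-s_i(t)\,\sgn(x-q_i(t))\big)e^{-|x-q_i(t)|},\qquad s_i\geq0.
\end{equation}
It loses energy as long as a shock is present, and the explicit multipeakon formulae cease to apply. We ask what is left, as $t\to\infty$, of such a solution and of any other dissipative solution.

\paragraph{Entropy solutions.} Equation \eqref{eqDP} can be written as
\begin{equation}\label{weak}
u_t+\left(\tfrac12u^2\right)_x+P_x=0,\qquad P=\tfrac34e^{-|x|}*u^2,
\end{equation}
so that $P-P_{xx}=\frac32u^2$. By an entropy solution we mean a function $u\in C([0,\infty);L^2(\R))$, bounded on every strip $[0,T]\times\R$, such that
\begin{equation}\label{entropy}
\eta(u)_t+q(u)_x+\eta'(u)P_x\leq0,\qquad q'(s)=s\eta'(s),
\end{equation}
in the sense of distributions, for all convex $\eta\in C^2(\R)$. Coclite and Karlsen \cite{CK} proved existence and uniqueness for initial data in $L^1\cap BV$, a class that contains all multipeakons. Our main theorem assumes neither integrability nor bounded variation.

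We recall the classical Oleinik estimate, which follows from Kruzhkov's uniqueness theorem \cite{Kr} and the maximum principle for the viscous approximation. If $u$ is a bounded entropy solution of $u_t+(u^2/2)_x=h$ for $t\geq t_0$, where $h$ is bounded, continuous and Lipschitz in $x$ with $h_x\leq k^2$, then $u_x\leq(t-t_0)^{-1}+k$. For $h=-P_x$ we have $h_x\leq\frac32u^2$, hence
\begin{equation}\label{oleinik}
u_x(t,.)\leq\frac1{t-t_0}+2\sup_{t_0\leq s\leq t}\norm{u(s)}_\infty .
\end{equation}

\paragraph{Overview.}
Our main result is Theorem \ref{thm_main}. It says that for every entropy solution there are constants $c_j\neq0$ and positions $x_j(t)=c_jt+o(t)$, receding from each other, such that
$$
\sup_{x\in\R}\Big|u(t,x)-\sum_jc_je^{-|x-x_j(t)|}\Big|\to0\qquad\mbox{as }t\to\infty.
$$
The sum may be empty, finite or infinite. The remainder also tends to zero in $L^2(|x|>\sigma t)$ for every $\sigma>0$. Corollary \ref{cor_shock} gives a stronger conclusion for multipeakons.

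The long-time behaviour of solutions to \eqref{eqDP} has been studied mostly in the absence of shocks. Lundmark and Szmigielski \cite{LS} solved the $n$-peakon equations with positive amplitudes. For $m\geq0$, Lin and Liu \cite{LL} proved orbital stability of the peakon and Molinet \cite{Mo} proved its asymptotic stability. Local decay near the origin is studied in \cite{ACKM}. To our knowledge, no asymptotic description of general entropy solutions was available, even for the family \eqref{shockpeakon}. For the isospectral Camassa-Holm flow the splitting into peakons, anticipated by McKean, was proved by Eckhardt and Teschl \cite{ET}; see also \cite{E}. Their method is inverse spectral theory. It does not apply here, because the spectral problem of \eqref{eqDP} is not self-adjoint and shocks change its spectrum.

In Section 2 we show that the variation of each first integral is bounded by the loss of energy. The integrals come from the Lax pair of \cite{DHH}, and we handle them through a generating function in the manner of \cite{KVZ}. In Section 3 we study solutions that are free of shocks for all positive and negative times. They obey a sign rule, whose proof is close to the breaking criterion of Brandolese \cite{B}, and two explicit identities single out the peakons among them. In Section 4 we apply this to the limits of translates of $u$, following the strategy of Martel and Merle \cite{MM}. An interaction functional of Glimm-Morawetz type (compare \cite{CKSTT}) shows that $u$ is close to a train of peakons at most times.

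The main step is the passage from most times to all times. A peakon of speed $c$ contributes $c^k/3$ to the $k$-th first integral. The integrals of degree two, three and four therefore behave like the mass, the momentum and twice the kinetic energy of a free gas. This leads to an asymptotic analogue of the pseudo-conformal law \cite{GV} (Lemma \ref{lemma_conf}), which forces every wave located at $x\approx ct$ to be the peakon of speed $c$.

\section{First integrals and dissipation}
A prime and $\partial$ denote differentiation in $x$, and integrals without limits are over $\R$. For $j=1,2$ let $T_j=(j-\partial)^{-1}$ and $T_j^*=(j+\partial)^{-1}$, that is
$$
T_j\phi(x)=\int_x^\infty e^{j(x-y)}\phi(y)dy,\qquad T_j^*\phi(x)=\int_{-\infty}^xe^{j(y-x)}\phi(y)dy.
$$
With $u\in L^2\cap L^\infty$ we associate the functions
$$
f=3T_2u-u,\qquad g=3T_2^*u-u,\qquad Y=\tfrac32T_1f^2,\qquad Q=\tfrac32T_1u^2-\tfrac12u^2.
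$$
In terms of Fourier multipliers, $f=\frac{1+\partial}{2-\partial}u$ and $Q=\frac12\frac{2+\partial}{1-\partial}u^2$. It follows that \eqref{weak} is equivalent to $f_t+Q_x=0$, and that
\begin{equation}\label{fQ}
u=3T_1^*f-f,\qquad \int fQ=\frac12\int u^3.
\end{equation}
The energy is $E(u)=\int f^2$. It satisfies $\frac14\norm{u}_2^2\leq E(u)\leq\norm{u}_2^2$.

For Lipschitz $u$ put $z=u-u'$. Then
\begin{equation}\label{rules}
u'=u-z,\qquad f'=2f-2u+z,\qquad g'=z-2g,\qquad Y'=Y-\tfrac32f^2.
\end{equation}
We also have
\begin{equation}\label{QY}
Q=Y+\tfrac12f^2+uf,
\end{equation}
since $1-\partial$ sends both sides to $u^2+uu'$. By approximation, \eqref{QY} holds for all $u\in L^2\cap L^\infty$. Finally, let
$$
F=\tfrac23(u+f)Y+\tfrac13f^3+uf^2,\qquad G=\tfrac38u^4+\tfrac12(P^2-P_x^2).
$$
One checks that $F'=2fQ'$ and $G'=\frac32u^2(uu'+P')$. Thus $F$ and $G$ are the fluxes of $f^2$ and $\frac12u^3$ for smooth solutions. For $u=ce^{-|x|}$ the function $f$ equals $2c(e^x-e^{2x})$ on $x<0$ and vanishes on $x>0$. Since this $u$ travels with speed $c$,
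\begin{equation}\label{peakon}
Q=cf,\qquad F=cf^2,\qquad G=\frac c2u^3,\qquad \int f^2=\frac{c^2}3,\qquad\frac12\int u^3=\frac{c^3}3.
\end{equation}

\paragraph{Densities.} We call $u$ a density of degree one. Further densities are obtained by applying $T_j$ or $T_j^*$, by taking linear combinations in a fixed degree, and by multiplication, under which degrees add. Thus $f,g$ have degree one, $Y,Q,P,P_x$ have degree two, $F$ has degree three and $G$ has degree four. For a density $d$ of degree $k$ the inequalities of H\"older and Young give
\begin{equation}\label{multilin}
\norm{d[u]-d[v]}_1\leq C(\norm{u}_k+\norm{v}_k)^{k-1}\norm{u-v}_k.
\end{equation}
If a weight $\omega>0$ satisfies $|\omega'|\leq\omega/2$, then $T_j$ and $T_j^*$ have norm at most $2$ on every $L^p(\omega\,dx)$, $p\geq1$. Hence, by \eqref{fQ},
\begin{equation}\label{weighted}
\int\omega\,|d[u]|\leq C\norm{u}_\infty^{k-2}\int\omega f^2,\qquad k\geq2.
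\end{equation}

From now on $u$ is a fixed non-zero entropy solution and $E(t)=E(u(t))$. Constants may depend on $u$ but not on time.

\begin{proposition}\label{prop_balance}
The energy $E(t)$ is non-increasing, $M=\sup_t\norm{u(t)}_\infty$ is finite, and $u_x\leq1+2M$ for $t\geq1$. Let $1\leq t_1<t_2$, let $\phi$ be a bounded Lipschitz function on $[t_1,t_2]\times\R$, and let $(\rho,J)$ be one of the pairs $(f^2,F)$ and $(\frac12u^3,G)$. Then
\begin{equation}\label{balance}
\left|\,\Big[\int\phi\rho\,dx\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int(\phi_t\rho+\phi_xJ)\,dx\,dt\,\right|\leq C\norm{\phi}_\infty\big(E(t_1)-E(t_2)\big).
\end{equation}
For the first pair and $\phi\geq0$ the expression between the bars is non-positive. Moreover, for every $\eta\in C^2$ the left-hand side of \eqref{entropy} is a measure of mass at most $C_\eta(E(t_1)-E(t_2))$ on $(t_1,t_2)\times\R$.
\end{proposition}
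\begin{proof}
We use the commutator argument of \cite{CET}. Let $v$ be the mollification of $u$ in $x$ at scale $\epsilon$, and let $\tau$ be the mollification of $u^2$ minus $v^2$. Then $\tau\geq0$, and $\norm{\tau}_1=\norm{u}_2^2-\norm{v}_2^2\to0$ as $\epsilon\to0$, locally uniformly in $t$. The function $v$ is $C^1$ in time with values in every Sobolev space. With all densities evaluated at $v$,
\begin{equation}\label{mollified}
v_t+vv_x+P_x=-\tfrac12\tau_x-\tfrac34(T_1-T_1^*)\tau,\qquad f_t+Q_x=-S_x,\quad S=\tfrac32T_1\tau-\tfrac12\tau.
\end{equation}
On a bounded time interval, write $\simeq$ for equality up to $a+b_x$ with $\norm{a}_1+\norm{b}_1=O(\norm{\tau}_1)$. Since $(v+f)_x=2f-v$ is bounded, \eqref{mollified} gives
\begin{equation}\label{defects}
\begin{gathered}
(f^2)_t+F_x\simeq v_x\tau,\qquad(\tfrac12v^3)_t+G_x\simeq\tfrac32vv_x\tau,\\
\eta(v)_t+q(v)_x+\eta'(v)P_x\simeq\tfrac12\eta''(v)v_x\tau.
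\end{gathered}
\end{equation}
Let $0<t_1<t_2$. By \eqref{oleinik}, $|v_x|+v_x$ is bounded on $[t_1,t_2]\times\R$ independently of $\epsilon$. Integrating the first relation we therefore get
\begin{equation}\label{dissipation}
\lim_{\epsilon\to0}\int_{t_1}^{t_2}\!\!\int|v_x|\tau\,dx\,dt=E(t_1)-E(t_2).
\end{equation}
Thus $E$ is non-increasing and $\norm{u(t)}_2^2\leq4E(0)$.

Any function with $u'\leq k$ satisfies $\norm{u}_\infty^3\leq3k\norm{u}_2^2$. Let $M_T=\sup_{t\leq T}\norm{u(t)}_\infty$. For $1\leq t\leq T$, \eqref{oleinik} yields $\norm{u(t)}_\infty^3\leq12E(0)(1+2M_T)$. So either $M_T=M_1$ or $M_T^3\leq12E(0)(1+2M_T)$. This shows that $M$ is finite, and the bound on $u_x$ follows. For the remaining claims, multiply \eqref{defects} by $\phi$, integrate, and let $\epsilon\to0$, using \eqref{dissipation} and the upper bound on $v_x$.
\end{proof}

\begin{corollary}\label{cor_cone}
There is $\Lambda>0$ such that $\int_{|x|>\Lambda t}|d[u(t)]|\,dx\to0$ as $t\to\infty$, for every density $d$ of degree at least two.
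\end{corollary}
\begin{proof}
Let $\theta(x)=(1+e^{-x/2})^{-1}$. All translates of $\theta$ and $\theta'$ are admissible weights in \eqref{weighted}. So there is $\Lambda_0$ such that $\int\theta'|F|\leq\Lambda_0\int\theta'f^2$ for every translate. By Proposition \ref{prop_balance}, $\int\theta(x-x_0-\Lambda_0t)f^2dx$ is non-increasing for $t\geq1$. At $t=1$ it is arbitrarily small if $x_0$ is large. Hence $\int\theta(x-\Lambda t)f^2dx\to0$ for $\Lambda>\Lambda_0$, and \eqref{weighted} gives the claim on $x>\Lambda t$. The region $x<-\Lambda t$ is treated with $\theta(-x)$.
\end{proof}

\paragraph{Generating function.} Let $\norm{u}_\infty\leq M$ and let $\lambda$ be a complex number with $|\lambda|\leq1/(50M)$, so that $\norm{\lambda f}_\infty\leq\frac1{20}$. The equation
\begin{equation}\label{riccati}
\kappa+\tfrac32T_1\kappa^2+T_1T_2\kappa^3=\lambda f
\end{equation}
has a unique solution $\kappa\in L^2$ with $\norm{\kappa}_\infty\leq\frac1{10}$. Indeed, on this set the nonlinear part is a contraction in both $L^2$ and $L^\infty$. The solution is analytic in $\lambda$ and in $u\in L^2\cap L^\infty$, and it is Lipschitz in $u$ with respect to the $L^2$ norm. We define the functionals $E_k$ by
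$$
\GF(u,\lambda)=\int(\lambda f-\kappa)=\int\left(\tfrac32\kappa^2+\tfrac12\kappa^3\right)=3\sum_{k\geq2}\frac{(-\lambda)^k}{k}E_k(u).
$$

\begin{theorem}\label{thm_int}
Each $E_k$ is the integral of a density of degree $k$. We have $E_2=E$,
\begin{equation}\label{E4}
E_4=\int\left(2Y^2+2f^2Y+4ufY-\tfrac13(f+g+2u)f^3\right),
\end{equation}
and $E_k(ce^{-|x|})=c^k/3$. Along an entropy solution
$$
|E_k(u(t_2))-E_k(u(t_1))|\leq C_k\big(E(t_1)-E(t_2)\big),\qquad1\leq t_1<t_2.
$$
In particular $E_k(u(t))$ has a limit as $t\to\infty$.
\end{theorem}
\begin{proof}
Equation \eqref{riccati} gives
$$
\kappa=\lambda f-\lambda^2Y+\lambda^3\big(3T_1(fY)-T_1T_2f^3\big)+\cdots,
$$
where the coefficient of $\lambda^k$ is a density of degree $k$. Substitute this into $\GF$ and use $T_1^*f=\frac13(u+f)$ and $T_2^*T_1^*f=\frac1{12}(f+g+2u)$. The formulae for $E_2$ and $E_4$ follow.

Put $y=1+\kappa$. Applying $(1-\partial)(2-\partial)$ we see that \eqref{riccati} is equivalent to
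$$
\MM=\lambda m,\qquad\mbox{where}\quad\MM=y''-3yy'+y^3-y.
$$
With $y=-\psi'/\psi$ this is the spectral problem $\psi'-\psi'''=\lambda m\psi$ of \cite{DHH}. For $u=ce^{-|x|}$ it is solved by $\psi=e^{-x}$ on $x>0$ and $\psi=e^{-x}(1+\lambda c(1-e^x)^2)$ on $x<0$. Therefore $\GF=\lambda c-\log(1+\lambda c)$ and $E_k=c^k/3$.

Next we show that $\GF$ is a first integral at every $u$ that belongs to all Sobolev spaces. In that case so does $\kappa$. The linearisation of $\MM$ is $\LL\delta=\delta''-3(y\delta)'+(3y^2-1)\delta$. It is injective on $L^2$, by the contraction property. Expanding the derivatives one finds
$$
\LL\big((uy+u')'\big)=u\MM'+3u'\MM+2ym'-m'',\qquad\LL\big((y'-y^2)'\big)=\MM''-2y\MM'.
$$
Hence the function $\Psi=uy+u'+\lambda^{-1}(y'-y^2+1)$ satisfies $\LL\Psi'=\lambda(um'+3u'm)$. So the variation $\delta f=-Q'$, which is the one prescribed by \eqref{eqDP}, gives $\delta\kappa=-\Psi'$ and $\delta\GF=\int(\Psi-\lambda Q)'=0$.

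For a general variation we have $\delta\GF=\lambda\int\zeta\,\delta f$, where $\zeta$ solves the adjoint equation
$$
\zeta+3\kappa T_1^*\zeta+3\kappa^2T_2^*T_1^*\zeta=3\kappa+\tfrac32\kappa^2.
$$
This equation and \eqref{riccati} show that $|\zeta|\leq C$ and $|\zeta'|\leq C(1+|u'|)$. We apply this to the mollified solution $v$. By \eqref{mollified} and the previous paragraph,
$$
\Big|\frac d{dt}\GF(v,\lambda)\Big|=\Big|\lambda\int\zeta S_x\Big|\leq C\int(1+|v_x|)\tau .
$$
Letting $\epsilon\to0$ and using \eqref{dissipation}, we bound the change of $\GF(u,\lambda)$ between $t_1$ and $t_2$ by $C(E(t_1)-E(t_2))$, uniformly in $\lambda$. Cauchy's formula gives the bound for each $E_k$.
\end{proof}

\section{Solutions without shocks}
In this section $u$ is a \emph{regular solution}. By this we mean a bounded Lipschitz function on the whole plane $\R^2$ that solves \eqref{weak} and satisfies $\sup_t\norm{u(t)}_2<\infty$. Put $\bar Y=\frac32T_1^*g^2$ and
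$$
I=\{x\in\R\ :\ Y(0,x)>0,\ \bar Y(0,x)>0\}.
$$

\begin{lemma}\label{lemma_sign}
The set $I$ is an open interval. If it is empty, then $u(0,x)=ce^{-|x-q|}$ for some $c,q\in\R$. At time zero, the functions $u,f,g,z$ are non-zero and have the same sign almost everywhere in $I$, and $zY=zf=0$ almost everywhere outside $I$.
\end{lemma}
\begin{proof}
Put $w=u+u'=2f-f'$. If $Y(x)=0$, then $f$ and $w$ vanish on $(x,\infty)$. If $\bar Y(x)=0$, then $g$ and $z=2g+g'$ vanish on $(-\infty,x)$. So $I$ is the intersection of two open half-lines, each possibly empty or equal to $\R$, and the claim about the complement of $I$ holds. If $I$ is empty, there is a point $q$ such that $u'=-u$ to the right of $q$ and $u'=u$ to the left of $q$. Then $u$ is a peakon or zero.

The flow $\varphi(t,x)$ of $u$ is bi-Lipschitz in $x$. A dot will denote the derivative along a characteristic $t\mapsto\varphi(t,x)$. We have $\ddot\varphi=-P_x$ along almost every characteristic, and by continuity along all of them. Since $P_{xx}=P-\frac32u^2$ is continuous, this ordinary differential equation can be differentiated in $x$ wherever $u(0,.)$ is differentiable. Thus $\dot u_x=-u_x^2-P_{xx}$ along almost every characteristic. As $P+P_x=Q+\frac12u^2$, we obtain $\dot w=2uw-w^2-Q$.

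Further, $f_t=-Q_x=uw-Q$ and $f_x=2f-w$, so $\dot f=2uf-Q$ along every characteristic. Let $A=w-f$ and $B=z-g$. Using \eqref{QY} and the symmetry $(t,x)\mapsto(-t,-x)$ of the equation, we get
\begin{equation}\label{chars}
\begin{aligned}
\dot f&=uf-(Y+\tfrac12f^2),&\qquad\dot A&=2uA-w^2,\\
\dot g&=-ug+(\bar Y+\tfrac12g^2),&\qquad\dot B&=-2uB+z^2.
\end{aligned}
\end{equation}
All these quantities are bounded.

Let $(\phi,j)$ be either $(f,1)$ or $(A,2)$, so that $\dot\phi\leq ju\phi$. We claim that $\phi g\geq0$. Suppose that $\phi<0<g$ at some time. By \eqref{chars} both signs persist for all later times, and $b=|\phi|g^j$ satisfies $\dot b\geq\frac j2gb$. So $b$ increases. Since $\phi$ is bounded, $g$ stays bounded away from zero. But then $b$ grows exponentially, which is impossible. The case $g<0<\phi$ is excluded by the same argument backwards in time. By symmetry we conclude that
$$
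fg\geq0,\qquad Ag\geq0,\qquad Bf\geq0,
$$
the first along all characteristics and the other two along almost all.

Let $x\in I$ and suppose that $f(0,x)=0$. Then $\dot f=-Y<0$, so $f$ changes sign along the characteristic. As $fg\geq0$, this forces $g(0,x)=0$. Then $\dot g=\bar Y>0$, and $fg<0$ for small $t\neq0$, a contradiction. Similarly $g(0,x)\neq0$. Hence $f$ and $g$ have the same strict sign on $I$. Almost everywhere in $I$ this is also the sign of $w=f+A$, of $z=g+B$ and of $u=\frac12(w+z)$.
\end{proof}

We now introduce the quartic functional
$$
N(u)=\int(Ff-Qf^2).
$$

\begin{theorem}\label{thm_rigid}
Let $U\neq0$ be the value of a regular solution at time zero. Then $N(U)\geq0$, with equality only if $U$ is a peakon. Moreover, for every $\xi\in\R$,
\begin{equation}\label{quadratic}
\xi^2E(U)-\xi\int U^3+E_4(U)\geq0,
\end{equation}
with equality only if $U=\xi e^{-|x-q|}$ for some $q\in\R$.
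\end{theorem}
\begin{proof}
We write $u$ for $U$. The rules \eqref{rules} give
$$
\begin{aligned}
(Y^2)'&=2Y^2-3f^2Y,\\
(f^2Y)'&=5f^2Y-4ufY+2zfY-\tfrac32f^4,\\
(ufY)'&=4ufY-2u^2Y-zfY+zuY-\tfrac32uf^3,\\
(u^2Y)'&=3u^2Y-2zuY-\tfrac32u^2f^2,\\
(guY)'&=zuY-zgY-\tfrac32guf^2,\\
(f^4)'&=8f^4-8uf^3+4zf^3,\\
(uf^3)'&=7uf^3-6u^2f^2-zf^3+3zuf^2,\\
(gf^3)'&=4gf^3-6guf^2+zf^3+3zgf^2.
\end{aligned}
$$
By \eqref{QY} we have $30(Ff-Qf^2)=20ufY-10f^2Y-5f^4$. According to the table, this equals
$$
z(7f+u)Y+\tfrac12z(7f+3u)f^2+\left(3ufY+2u^2Y-2f^2Y-f^4-\tfrac12uf^3\right)'.
$$
In the same way, the integrand in \eqref{E4} equals
$$
Q^2+zg\left(\tfrac13Y+\tfrac14f^2\right)+\left(\tfrac12Y^2+\tfrac12f^2Y+ufY+\tfrac23u^2Y+\tfrac13guY+\tfrac1{48}f^4-\tfrac1{12}gf^3\right)'.
$$
The differentiated expressions vanish at infinity, because $u$ is Lipschitz and square integrable. Integrating and using \eqref{fQ} we arrive at
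$$
\begin{aligned}
30N(u)&=\int z\left((7f+u)Y+\tfrac12(7f+3u)f^2\right),\\
\xi^2E(u)-\xi\int u^3+E_4(u)&=\int(Q-\xi f)^2+\int zg\left(\tfrac13Y+\tfrac14f^2\right).
\end{aligned}
$$
By Lemma \ref{lemma_sign}, both integrands that contain $z$ are positive almost everywhere in $I$ and zero almost everywhere outside. This proves the two inequalities. In either case equality implies that $I$ is empty, so $u$ is a peakon of some amplitude $c\neq0$. Equality in \eqref{quadratic} also gives $Q=\xi f$, and then $c=\xi$ by \eqref{peakon}.
\end{proof}

\section{Resolution into peakons}
We return to an arbitrary entropy solution $u$. Its translates at late times converge to solutions of the kind just studied.

\begin{lemma}\label{lemma_profiles}
Every sequence $t_n\to\infty$ has a subsequence for which there is an at most countable, possibly empty, family of sequences $x_n^j$ and functions $U_j\neq0$ with the following properties.
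\begin{itemize}
\item[(a)] $U_j$ is the value of a regular solution at time zero, $u(t_n,x_n^j+.)\to U_j$ locally uniformly, and $\sum_j\norm{U_j}_2^2\leq4E(0)$.
\item[(b)] $|x_n^i-x_n^j|\to\infty$ for $i\neq j$, and $x_n^j/t_n\to\xi_j\in[-\Lambda,\Lambda]$.
\item[(c)] The remainders $r_n^l=u(t_n)-\sum_{j\leq l}U_j(.-x_n^j)$ satisfy $\lim_{l\to\infty}\limsup_n\norm{r_n^l}_\infty=0$.
\item[(d)] For every density $d$ of degree $k\geq3$ and every bounded continuous function $\chi$,
$$
\int\chi(x/t_n)\,d[u(t_n)]\,dx\to\sum_j\chi(\xi_j)\int d[U_j].
$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $x_n$ be any sequence. The translates $u(t_n+.,x_n+.)$ are uniformly bounded, and their $x$-derivatives are bounded above. So they have uniformly bounded local variation in $x$, and by \eqref{weak} they are uniformly Lipschitz in time with values in $L^1_{loc}$. A subsequence converges in $L^1_{loc}$, locally uniformly in time, to a bounded solution $\tilde u$ of \eqref{weak} on $\R^2$ with $\norm{\tilde u(t)}_2^2\leq4E(0)$.

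Since $E(t)$ has a limit, Proposition \ref{prop_balance} shows that $\tilde u$ satisfies \eqref{entropy} with equality. Hence $\tilde u(-t,-x)$ satisfies \eqref{entropy} as well. Applying \eqref{oleinik} to both solutions with $t_0\to-\infty$ we get $|\tilde u_x|\leq2M$. Thus $\tilde u$ is regular. Functions whose derivatives have a common upper bound, and which converge in $L^1_{loc}$ to a continuous function, converge locally uniformly. So the convergence at time zero is locally uniform.

We choose the profiles inductively, starting from $r_n^0=u(t_n)$. Suppose that $l$ of them have been chosen, and pass to a subsequence along which $\norm{r_n^l}_\infty\to\epsilon_l$. If $\epsilon_l=0$ we stop. Otherwise we take $x_n^{l+1}$ with $|r_n^l(x_n^{l+1})|\geq\epsilon_l/2$ for large $n$. For $j\leq l$ the remainder tends to zero locally uniformly around $x_n^j$, so $|x_n^{l+1}-x_n^j|\to\infty$. The first part of the proof gives a limit $U_{l+1}$ with $|U_{l+1}(0)|\geq\epsilon_l/2$, and therefore $\epsilon_l^3\leq C\norm{U_{l+1}}_2^2$. Fatou's lemma gives the bound on the sum in (a), whence $\epsilon_l\to0$. By Corollary \ref{cor_cone}, $\limsup_n|x_n^j|/t_n\leq\Lambda$. A diagonal subsequence satisfies (a), (b) and (c).

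It remains to prove (d). By (a) and (b), $\limsup_n\norm{r_n^l}_2$ is bounded independently of $l$. Hence $\limsup_n\norm{r_n^l}_k\to0$ as $l\to\infty$. By \eqref{multilin} we may replace $u(t_n)$ with the finite sum $\sum_{j\leq l}U_j(.-x_n^j)$, at the cost of an error that vanishes as $l\to\infty$. A product of two functions translated away from each other tends to zero in the relevant $L^p$ norm. By induction on the construction of $d$, the density of the finite sum therefore differs from $\sum_{j\leq l}d[U_j](.-x_n^j)$ by $o(1)$ in $L^1$. Now (d) follows by dominated convergence. The series converges absolutely because $\sum_j\norm{U_j}_k^k<\infty$.
\end{proof}

\begin{lemma}\label{lemma_inter}
As $T\to\infty$ we have $\frac1T\int_1^T|N(u(t))|\,dt\to0$.
\end{lemma}
\begin{proof}
Fix $T>1$. Let $D=(T^{-1}+\partial)^{-1}$, which is the convolution with $e^{-x/T}$ restricted to $x>0$, and put $\phi=Df$. Then $\norm{\phi}_\infty\leq C\sqrt T$ by the Cauchy-Schwarz inequality, and $\norm{DQ}_\infty\leq\norm{Q}_1\leq C$. Since $f_t+Q_x=0$,
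$$
\phi_x=f-T^{-1}\phi,\qquad\phi_t=-Q+T^{-1}DQ.
$$
So $\phi$ is bounded and Lipschitz, and $\int(\phi_tf^2+\phi_xF)\,dx=N(u(t))+O(T^{-1/2})$. Estimate \eqref{balance} on $[1,T]$ now gives
$$
\Big|\int_1^TN(u(t))\,dt\Big|\leq C\sqrt T.
$$
On the other hand, Lemma \ref{lemma_profiles}(d) and Theorem \ref{thm_rigid} imply that $\liminf_{t\to\infty}N(u(t))\geq0$. Thus the negative part of $N(u(t))$ tends to zero, and the lemma follows.
\end{proof}

Fix a smooth function $\chi$ with compact support such that $\chi(\xi)=\xi$ for $|\xi|\leq2\Lambda$. Under the integral sign, $\chi$ will stand for $\chi(x/t)$. Define
$$
V(t)=\int(\chi^2f^2-\chi u^3)\,dx+E_4(u(t)).
$$
For well separated peakons with amplitudes $c_j$ and positions $x_j$ in $|x|\leq2\Lambda t$, this is approximately $\frac13\sum c_j^2(x_j/t-c_j)^2$.

\begin{lemma}\label{lemma_conf}
We have $V(t)\to0$ as $t\to\infty$. Consequently every profile in Lemma \ref{lemma_profiles} is a translate of $\xi_je^{-|x|}$.
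\end{lemma}
\begin{proof}
Consider the bounded function
$$
W(t)=\int\left(\chi\,(F-\tfrac12u^3)-G\right)dx+E_4(u(t)).
$$
Suppose that $t_n\to\infty$ and $N(u(t_n))\to0$. By Lemma \ref{lemma_profiles}(d) and Theorem \ref{thm_rigid}, all profiles of any subsequence are peakons. For a peakon $\int F=\frac12\int u^3$ and $\int G=E_4$, by \eqref{peakon} and Theorem \ref{thm_int}. Using (d) again we get $W(t_n)\to0$. Hence for every $\epsilon>0$ there is $C_\epsilon$ such that $|W(t)|\leq\epsilon+C_\epsilon|N(u(t))|$ for all large $t$. Lemma \ref{lemma_inter} yields
\begin{equation}\label{meanW}
\frac1T\int_1^T|W(t)|\,dt\to0.
\end{equation}

Apply \eqref{balance} on $[\sqrt T,T]$ to the pair $(f^2,F)$ with $\phi=t^2\chi^2$, and to the pair $(\frac12u^3,G)$ with $\phi=-2t^2\chi$. The right-hand sides are $o(T^2)$, because $E(t)$ has a limit. For $|x|\leq2\Lambda t$ the two test functions equal $x^2$ and $-2tx$. Elsewhere their first derivatives are $O(t)$, so by Corollary \ref{cor_cone} that region contributes $o(T^2)$. Since $E_4(u(t))$ has a limit, we also have
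$$
\Big[t^2E_4(u(t))\Big]_{\sqrt T}^T=\int_{\sqrt T}^T2tE_4(u(t))\,dt+o(T^2).
$$
Adding the three relations gives
$$
T^2V(T)=TV(\sqrt T)+\int_{\sqrt T}^T2tW(t)\,dt+o(T^2).
$$
As $V$ is bounded, \eqref{meanW} implies that $V(T)\to0$.

Now take any subsequence as in Lemma \ref{lemma_profiles}. Apply (d) to the cubic and quartic parts of $V(t_n)$, and Fatou's lemma to the non-negative quadratic part. We obtain
$$
0=\lim_nV(t_n)\geq\sum_j\Big(\xi_j^2E(U_j)-\xi_j\int U_j^3+E_4(U_j)\Big).
$$
By Theorem \ref{thm_rigid} each term is zero and $U_j$ is a translate of $\xi_je^{-|x|}$.
\end{proof}

\begin{theorem}\label{thm_main}
Let $u$ be an entropy solution of the Degasperis-Procesi equation. There exist an empty, finite or infinite sequence of real numbers $c_j\neq0$ with $\sum c_j^2<\infty$, and functions $x_j(t)$, such that, as $t\to\infty$,
$$
x_j(t)/t\to c_j,\qquad|x_i(t)-x_j(t)|\to\infty\quad(i\neq j),
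$$
and the remainder
$$
r(t,x)=u(t,x)-\sum_jc_je^{-|x-x_j(t)|}
$$
satisfies
$$
\norm{r(t)}_\infty\to0,\qquad\int_{|x|>\sigma t}r(t,x)^2\,dx\to0\quad\mbox{for every }\sigma>0.
$$
Moreover,
$$
\sum_jc_j^2=3\lim_{t\to\infty}\big(E(u(t))-E(r(t))\big),\qquad\sum_jc_j^k=3\lim_{t\to\infty}E_k(u(t))\quad(k\geq3).
$$
\end{theorem}
\begin{proof}
Take a subsequence as in Lemma \ref{lemma_profiles}. By Lemma \ref{lemma_conf}, after bounded shifts of the points $x_n^j$, we have $U_j=\xi_je^{-|x|}$ with $\xi_j\neq0$ and $\sum\xi_j^2\leq4E(0)$. Property (d) and Theorem \ref{thm_int} give
$$
\sum_j\xi_j^k=3\lim_{t\to\infty}E_k(u(t)),\qquad k\geq3.
$$
So the moments of the finite measure $\sum_j\xi_j^4\delta_{\xi_j}$ on $[-\Lambda,\Lambda]$ do not depend on the sequence $t_n$. Neither do the numbers $\xi_j$, counted with multiplicity. We call them $c_1,c_2,\ldots$, in order of non-increasing modulus, and denote their number by $\nu\leq\infty$. If $\nu$ is finite we set $c_{\nu+1}=0$.

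For finite $l\leq\nu$, let $\delta_l(t)$ be the infimum of those $\delta>0$ for which there are points $y_1,\ldots,y_l$ with
$$
|y_j/t-c_j|<\delta,\qquad|y_i-y_j|>1/\delta\quad(i\neq j),\qquad\Big\lVert u(t)-\sum_{j\leq l}c_je^{-|.-y_j|}\Big\rVert_\infty<|c_{l+1}|+\delta.
$$
By (b) and (c), every sequence of times tending to infinity has a subsequence along which $\delta_l\to0$. Hence $\delta_l(t)\to0$ as $t\to\infty$. If $\nu$ is finite, put $l(t)=\nu$. Otherwise let $l(t)\to\infty$ so slowly that $\delta_{l(t)}(t)\to0$. For $j\leq l(t)$ let $x_j(t)$ be the points $y_j$ corresponding to some $\delta<\delta_{l(t)}(t)+1/t$. Place the remaining points so that, for large $t$, all mutual distances are at least one.

With this separation, the tails of the series $s=\sum c_je^{-|x-x_j(t)|}$ are small in $L^2\cap L^\infty$, uniformly for large $t$. It follows that $\norm{r(t)}_\infty\to0$, and $r(t)$ stays bounded in $L^2$. The same two statements hold for $f[r]$. Since $f[s]$ is uniformly approximated in $L^2$ by finite sums, which are bounded in $L^1$, we get $\int|f[s]f[r]|\to0$. Also $E(s)\to\frac13\sum c_j^2$. This proves the formula for $\sum c_j^2$.

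Finally, $V(t)\to0$ and property (d) give
$$
\int\chi^2f[u]^2\to\frac23\sum_jc_j^4-\frac13\sum_jc_j^4=\frac13\sum_jc_j^4.
$$
The integral $\int\chi^2f[s]^2$ has the same limit, so $\int\chi^2f[r]^2\to0$. On $|x|>2\Lambda t$ both $f[u]$ and $f[s]$ tend to zero in $L^2$. Thus $f[r]\to0$ in $L^2(|x|>\sigma t)$ for every $\sigma>0$. The same holds for $r=3T_1^*f[r]-f[r]$, because the kernel of $T_1^*$ decays exponentially.
\end{proof}

We come back to the question about multipeakons. We use the following result of Lundmark \cite{L}. The ansatz \eqref{shockpeakon} reduces \eqref{weak} to a system of ordinary differential equations for $(q_i,p_i,s_i)$, which is smooth while the points $q_i$ are distinct. The velocity $\dot q_i$ is the mean of the one-sided limits of $u$ at $q_i$. The system preserves the conditions $s_i\geq0$, and under these conditions $u$ is an entropy solution.

\begin{corollary}\label{cor_shock}
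Let $u(0)$ be of the form \eqref{shockpeakon}, for instance an $n$-peakon with amplitudes of arbitrary signs, and let $u$ be the entropy solution of \cite{CK}. Then the number of peakons in Theorem \ref{thm_main} is at most $n$, and at most $n-1$ if a collision occurs. The remainder tends to zero in $L^1\cap L^\infty$, and
$$
\sum_jc_j=\sum_{i=1}^np_i(0),\qquad\sum_jc_j^2=3\lim_{t\to\infty}E(u(t)).
$$
\end{corollary}
\begin{proof}
By uniqueness, $u$ is given by Lundmark's system as long as the solution of that system exists. Suppose that it ceases to exist at a finite time $t^*$. The velocities $\dot q_i$ are bounded, so the points $q_i$ have limits. The function $u(t^*)$ is bounded, square integrable and has no upward jumps, and it satisfies $u''=u$ away from these limits. Hence it is again of the form \eqref{shockpeakon}. At least two of the limits coincide, since otherwise the coefficients would stay bounded and the system could be continued. We restart it with fewer points. It follows that $u(t)$ has the form \eqref{shockpeakon} for all $t$, with at most $n-1$ points after the first collision.

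The limit of $u(t,x_j(t)+.)$ does not satisfy $u''=u$ on $(-1,1)$. So for large $t$ each $x_j(t)$ lies within distance one of some $q_i(t)$. This bounds the number of peakons.

The remainder satisfies $r''=r$ away from at most $2n$ points. On each complementary interval $(a,b)$ the maximum principle gives $|r|\leq\norm{r}_\infty(e^{a-x}+e^{x-b})$. Hence $\norm{r}_1\leq(4n+2)\norm{r}_\infty\to0$. The two formulae follow from the conservation of $\int u=2\sum p_i$ and from $E(r)\to0$.
\end{proof}

\paragraph{The remainder and the final speeds.} The train in Theorem \ref{thm_main} can be empty, as the solution $-(1+t)^{-1}\sgn(x)e^{-|x|}$ shows \cite{L}. For general data we have proved that the remainder tends to zero in every $L^p$ with $p>2$, and that its energy is confined to a region $|x|=o(t)$. We have not proved that this energy tends to zero, except in the setting of Corollary \ref{cor_shock}. The method also gives no rate of convergence. It identifies the speeds $c_j$ through the limits of the first integrals, but it gives no formula for them in terms of the initial data once shocks have formed.

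\end{document}
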